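\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\ts}{\theta_{\ast}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\CV}{CV}

\title{On the Optimality of Cross-Validation for Regularized M-estimators under Dependence}
\author{Claude}
\date{Autonomous unpublished manuscript}

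\begin{document}
\maketitle

\begin{abstract}
We determine when cross-validation finds the best penalty level for an $\ell^1$-penalized M-estimator computed from $\beta$-mixing data with $d\ge n$ regressors. The loss is convex and need not be smooth, so quantile regression is included. The answer depends on the \emph{leakage}, the regression coefficient of the validation score on the training score. If the leakage is $o(1/\log d)$, cross-validation is asymptotically optimal: its excess risk divided by that of the best penalty level tends to one. With enough folds this holds for the estimator refitted on the whole sample. If the leakage exceeds a constant times $1/\log d$, cross-validation overfits and can lose a power of $n$. Consequently, when scores are positively autocorrelated, folds made of blocks of length $b$ are optimal if $b/\log d\to\infty$ and fail if $b\le c\log d$. Shuffled folds fail under any fixed positive autocorrelation, however weak. The proof shows that along the regularization path, also below the noise level, the error is equivalent to that of soft thresholding the score.
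\end{abstract}

\section{Introduction}

The penalty level of a regularized M-estimator must be chosen from the data, and most practitioners choose it by cross-validation. With time series this is hard to justify, because the observations held out are not independent of those used for fitting. Pouzo \cite{Pouzo15} studied regularized M-estimators under $\beta$-mixing, with high-dimensional quantile regression as the leading example, and proposed a rule of Lepski type instead. That rule takes the variance term of the error as an input, so it requires knowledge of the dependence. It matches an upper bound for the error up to constants. One would like a rule that needs no such input and is \emph{asymptotically optimal} in the sense of Li \cite{Li}: its loss, divided by the loss of the best penalty level for the sample at hand, tends to one.

This paper determines when cross-validation has that property for $\ell^1$-penalized M-estimators with $d\ge n$ regressors and rapidly mixing data. The deciding quantity is the regression coefficient of the average score in the validation set on the average score in the training set. We call it the \emph{leakage}. It is zero for independent data. Theorem \ref{thm:cv} shows that there is a threshold at leakage of order $1/\log d$. Well below the threshold, cross-validation is asymptotically optimal. Above it, the selected fit has an error almost as large as if it had been filled with as many irrelevant regressors as it is allowed to contain.

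Three consequences follow. First, ordinary cross-validation with contiguous folds, followed by a refit on the whole sample, is asymptotically optimal if the number of folds grows faster than $\log^2d$. It needs no gaps and no estimate of a long-run variance. Second, if the folds are made of blocks of length $b$ and the scores are positively autocorrelated, the critical block length is of order $\log d$, even when the autocorrelations vanish beyond lag one. Shuffled folds, a common software default, then fail however weak the autocorrelation is. Third, if the scores are serially uncorrelated, as in a correctly specified dynamic model, shuffling is harmless.

The usual theory of $\ell^1$ penalties requires a penalty level above the noise level, whereas cross-validation inspects all levels. We therefore first prove a result about the whole path (Theorem \ref{thm:path}). At all penalty levels simultaneously, as soon as either quantity is small, the estimation error is within constant factors of the error of soft thresholding the score.

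The results have limits. They are asymptotic, they assume sub-Gaussian regressors and scores, and they locate the threshold only up to a constant factor. The mixing time and the number of folds must be $n^{o(1)}$, which excludes the slow polynomial mixing of \cite{Pouzo15} and leave-one-out validation. For folds that are not contiguous, the positive result requires a mild cap on the size of the fitted models.

\medskip
\textbf{Related Literature.} Asymptotic optimality of cross-validation is classical for linear estimators \cite{Li,Andrews}. For independent data, general oracle inequalities cover the estimators fitted on the training sets \cite{VDL,LM}, but not the refitted one. For the refitted least squares Lasso with independent data, Chetverikov, Liao and Chernozhukov \cite{CLC} obtain the optimal rate up to a logarithmic factor. As they do, we pass through a bound on the number of selected variables; theirs rests on the degrees-of-freedom formula and ours does not. Miolane and Montanari \cite{MM} justify cross-validation for Gaussian designs with $d$ proportional to $n$. Chetverikov and S{\o}rensen \cite{CS} point out that error bounds for other cross-validated $\ell^1$-penalized M-estimators were unknown. To our knowledge, optimality with constant one for the refitted estimator in the present sparse regime is new even for independent data.

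That correlated errors make cross-validation undersmooth is well known in kernel regression \cite{Hart,ChuMarron}. Remedies based on blocks and gaps appear in \cite{BCN,Racine}, and the bias is expressed as a covariance in \cite{RR}. That ordinary cross-validation remains valid when errors are uncorrelated was observed in low dimensions in \cite{BN,BHK}. Our contribution to this line is the high-dimensional theory and its dimension-dependent threshold. The maximal inequalities of \cite{Pouzo15,Pouzo24,DM} allow slower mixing than we do, but give upper bounds up to constants.

Comparisons of the Lasso with a proximal step or with soft thresholding, at suitably large penalty levels, are in \cite{BK,GGWM}. Lower bounds and instance-wise rates in Gaussian linear models are in \cite{Bellec,LS}. For penalized quantile regression see \cite{BC}. Our Gaussian approximation uses Lindeberg's method with a soft maximum, as in \cite{Chatterjee,CCK13}. Lemma \ref{lem:flat} is in the spirit of anti-concentration for Gaussian maxima \cite{CCK15}.

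\medskip
\textbf{Roadmap.} Section \ref{sec:ex} gives examples. Section \ref{sec:model} states the assumptions. Section \ref{sec:main} contains the two theorems, and Section \ref{sec:folds} applies them to the choice of folds. The proofs are in the Appendix.

\medskip
\textbf{Notation.} We write $[n]=\{1,\dots,n\}$, $|\cdot|$ for the Euclidean norm, $|\cdot|_1$ and $|\cdot|_\infty$ for the $\ell^1$ and maximum norms, and $|y|_0$ for the number of nonzero coordinates of $y$. A vector is $m$-sparse if $|y|_0\le m$. The Euclidean norm of the $m$ coordinates of $y$ that are largest in absolute value is $\|y\|_{(m)}$. Soft thresholding is $S_\lambda(y)_j=\operatorname{sign}(y_j)(|y_j|-\lambda)_+$. For matrices, $\|\cdot\|$ is the operator norm and $\preceq$ the semidefinite order. The average over $i\in I$ is $P_I$.

Everything may depend on $n$ except a constant $A\ge3$. The positive constants $c,C$ depend only on $A$. Inequalities are meant for large $n$, and ``w.p.a.1'' means with probability approaching one. With $K$ the number of folds and $q$ the mixing time, both defined below, let
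\[
L=\log d,\qquad \Delta=KqL .
\]
We write $a=\tO(b)$ if $|a|\le\Delta^Cb$ for some constant $C$, and $a\ll b$ if $\Delta^Ca/b\to0$ for \emph{every} constant $C$. When $\Delta=n^{o(1)}$, a gap of any fixed power of $n$ suffices for $\ll$.

\section{Illustrative Examples}\label{sec:ex}

\begin{example}[High-dimensional median regression]\label{ex:qr}
Let $Y_i=X_i^T\ts+\nu_i$, where $\nu$ and the $d$ coordinates of $X$ are independent Gaussian AR(1) processes with unit variance and a fixed coefficient $a\in(0,1)$. Let $d=n^2$, and let $\ts$ have $\lfloor\sqrt n\rfloor$ entries equal to one and the others zero. Fit an $\ell^1$-penalized median regression. Choose the penalty level on a fine grid by cross-validation with $\lceil\log^3n\rceil$ folds, among fits with at most $n^{0.9}$ regressors, and refit.

The best penalty level gives excess risk $n^{-1/2+o(1)}$. Suppose blocks of $b$ consecutive observations are dealt to the folds in turn. If $b/\log n\to\infty$, the cross-validated estimator attains the best excess risk up to a factor $1+o_P(1)$. If $b\le c(a)\log n$, or if the folds are shuffled, its excess risk is at least $n^{-0.1-o(1)}$. With shuffled folds and no cap on the number of regressors, the excess risk exceeds every fixed negative power of $n$. All this holds however small $a$ is. $\triangle$
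\end{example}

\begin{example}[Dynamic models]
Suppose $X_i$ contains lagged variables and $X_i^T\ts$ is the conditional mean, or a conditional quantile, of $Y_i$ given $X_i$ and the whole past. Then the scores are martingale differences and the leakage is zero for every choice of folds. Under the assumptions below, cross-validation is asymptotically optimal even with shuffled folds, although training and validation sets are then far from independent. $\triangle$
\end{example}

\section{The Model and the Regularized Estimator}\label{sec:model}

\subsection{The Data}

Let $Z_i=(X_i,Y_i)\in\R^d\times\R$, $i\in\mathbb Z$, be strictly stationary, with $d\ge n$. We observe $Z_1,\dots,Z_n$. Let $\beta(j)$ be the total variation distance between the joint law of $(Z_i)_{i\le0}$ and $(Z_i)_{i\ge j}$ and the product of their laws. The \emph{mixing time} $q$ is a positive integer with $\beta(q)\le n^{-5}$.

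\subsection{The Model}

The loss is $\phi(z,\theta)=\ell(y,x^T\theta)$, where $\ell\ge0$ is convex in its second argument. The parameter of interest $\ts$ minimizes $E[\phi(Z,\theta)]$, and the excess risk is $\cE(\theta)=E[\phi(Z,\theta)-\phi(Z,\ts)]$. Let $-\varepsilon$ be a subgradient of $\ell(Y,\cdot)$ at $X^T\ts$. We call $\varepsilon X$ the \emph{score}, and put
\[
D(Z,v)=\ell(Y,X^T\ts+v)-\ell(Y,X^T\ts)+\varepsilon v\ \ge 0 .
\]

\begin{assumption}\label{as:model}
(i) $E[\varepsilon X]=0$, and $\varepsilon$ and $u^TX$, $|u|=1$, have sub-Gaussian norm at most $A$.

(ii) There is $U=U(Z)\in[0,\infty]$ with $\mathbf P(U\le t\mid X)\le At$ for all $t\ge0$, such that every subgradient $w$ of $D(Z,\cdot)$ at any $v$ satisfies $|w|\le A(|v|+1\{U\le|v|\})$.

(iii) $\theta\mapsto\cE(\theta)-|\theta-\ts|^2/A$ is convex on $\{|\theta-\ts|\le1/A\}$.
\end{assumption}

Part (ii) holds with $U=\infty$ for losses with a Lipschitz derivative, such as the square, logistic, Huber and expectile losses. For quantile regression it holds with $U=|Y-X^T\ts|$ if the conditional density of $Y$ is bounded. Part (iii) then holds if that density is bounded below near $X^T\ts$ and the eigenvalues of $E[XX^T]$ are bounded below.

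\subsection{The Estimator and the Validation Scheme}

For $I\subseteq[n]$ and $\lambda>0$, let $\hat\theta_I(\lambda)$ be a minimizer of
\[
F(\theta)=P_I\,\phi(Z,\theta)+\lambda|\theta|_1
\]
that is $n$-sparse and is a measurable function of $(Z_i)_{i\in I}$.\footnote{An $n$-sparse minimizer exists. If a minimizer has more than $n$ nonzero coordinates, some direction within its support leaves all $X_i^T\theta$ unchanged. Along it $F$ is affine, hence constant, until a coordinate vanishes. The same holds for $F$ plus a linear function, whenever a minimizer exists.} We omit the subscript when $I=[n]$, so $\hat\theta(\lambda)$ is the full-sample estimator.

A \emph{validation scheme} consists of non-random pairs of disjoint sets $T_k,V_k\subseteq[n]$, $k\le K$, with $|T_k|\ge n/A$ and $|V_k|\ge n/(AK)$. They are the training and validation sets. In $K$-fold cross-validation the $V_k$ partition $[n]$ and $T_k=[n]\setminus V_k$. Given a grid $\Lambda$ and a cap $M$, let $\hat\lambda$ minimize
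\[
\frac1K\sum_{k=1}^KP_{V_k}\,\phi\big(Z,\hat\theta_{T_k}(\lambda)\big)
\]
over those $\lambda\in\Lambda$ for which every $\hat\theta_{T_k}(\lambda)$ is $M$-sparse. ``Without the cap'' means minimizing over all of $\Lambda$.

Let $\xi_I=P_I[\varepsilon X]$ be the average score over $I$.

\begin{assumption}\label{as:var}
There is $\sigma^2\in[1,q]$ such that, with $n_\ast=n/\sigma^2$,
\[
\Cov\Big(\sum_{i\le n}a_i\varepsilon_iX_i\Big)\preceq A\sigma^2|a|^2\,\mathrm{Id}\quad\text{for all }a\in\R^n,
\]
and $\Cov(\xi_I)\succeq(An_\ast)^{-1}\mathrm{Id}$ for $I\in\{[n],T_1,\dots,T_K\}$.
\end{assumption}

Borrowing the term from \cite{Pouzo15}, we call $n_\ast$ the \emph{effective number of observations}. Here it is determined by the long-run variance of the score and not by the mixing coefficients. The procedure does not use it. Finally, let
\[
s_\ast=\sum_{j\le d}\min\{n\theta_{\ast j}^2,1\}
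\]
be the effective sparsity. Exact sparsity is not needed.

\begin{assumption}\label{as:size}
(i) $1\ll s_\ast\ll M\ll n$. (ii) $\Lambda\subset(0,\infty)$ has at most $\Delta^A$ elements and meets $[\lambda,(1+1/L)\lambda]$ for every $\lambda\in[1/n,1]$.
\end{assumption}

The condition $1\ll s_\ast$ plays the role of Li's condition that the best risk be of larger order than $1/n$. The grid may contain arbitrarily small penalty levels.

\section{Main Results}\label{sec:main}

\begin{definition}[Leakage]
For $u\ne0$ let
\[
\vartheta_k(u)=\frac{\Cov(u^T\xi_{V_k},\,u^T\xi_{T_k})}{\Var(u^T\xi_{T_k})}.
\]
The upper and lower leakage of the scheme are $\vartheta^+=\sup_{k,u}|\vartheta_k(u)|$ and $\vartheta^-=\inf_{k,u}\vartheta_k(u)$.
\end{definition}

Let $\bar\cE(\lambda)=K^{-1}\sum_k\cE(\hat\theta_{T_k}(\lambda))$ be the average excess risk of the training fits.

\begin{theorem}\label{thm:cv}
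Suppose Assumptions \ref{as:model}--\ref{as:size} hold. There are $c,C>0$ such that the following statements hold w.p.a.1.
\begin{enumerate}
\item If $\vartheta^+\log d\le c$, then
\[
\bar\cE(\hat\lambda)\le\big(1+C\vartheta^+\log d+o(1)\big)\min_{\lambda\in\Lambda}\bar\cE(\lambda).
\]
If every $V_k$ is an interval, this also holds without the cap.
\item If $\vartheta^-\log(d/M)\ge C$, then, with or without the cap,
\[
\bar\cE(\hat\lambda)\ge\Delta^{-C}\,\frac Mn,\qquad\text{whereas}\qquad\min_{\lambda\in\Lambda}\bar\cE(\lambda)\le\Delta^{C}\,\frac{s_\ast}n .
\]
\item If $\max_k(n-|T_k|)=o(n/\log^2d)$, both statements hold with $\bar\cE(\lambda)$ replaced by the excess risk $\cE(\hat\theta(\lambda))$ of the full-sample estimator.
\end{enumerate}
\end{theorem}

\begin{proof}See Appendix \ref{app:cv}.\end{proof}

If $M\le n^{1-1/A}$, then $\log(d/M)\ge A^{-1}\log d$. So parts 1 and 2 meet, up to a constant, whenever $\vartheta^+$ and $\vartheta^-$ are of the same order. For $K$ folds of comparable size, the condition of part 3 is $K/\log^2d\to\infty$. Together with $\vartheta^+\log d\to0$ it gives
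\[
\frac{\cE(\hat\theta(\hat\lambda))}{\min_{\lambda\in\Lambda}\cE(\hat\theta(\lambda))}\longrightarrow1\quad\text{in probability.}
\]

The proof relies on a description of the regularization path. Let
\[
h_I(\lambda)=\hat\theta_I(\lambda)-\ts,\qquad\rho_I(\lambda)=|S_\lambda(\ts+\xi_I)-\ts|,\qquad x_0=\Delta^{-1}\sqrt{s_\ast/n}.
\]

\begin{theorem}\label{thm:path}
Suppose Assumptions \ref{as:model}, \ref{as:var} and \ref{as:size}(i) hold, and let $x_1\ll1$. Then w.p.a.1, for all $I\in\{[n],T_1,\dots,T_K\}$ and all $\lambda>0$ with $\min\{|h_I(\lambda)|,\rho_I(\lambda)\}\le x_1$,
\[
c\rho_I(\lambda)\le|h_I(\lambda)|\le C\rho_I(\lambda),\qquad|\hat\theta_I(\lambda)|_0\le Cn_\ast|h_I(\lambda)|^2\log d,\qquad|h_I(\lambda)|\ge x_0 .
\]
\end{theorem}

\begin{proof}See Appendix \ref{app:path}.\end{proof}

\begin{remark}
In $K$-fold cross-validation $\xi_{[n]}$ is a convex combination of the $\xi_{T_k}$. Since $S_\lambda$ is monotone in each coordinate, $\rho_{[n]}^2\le\sum_k\rho_{T_k}^2$. In the situation of part 1, Theorem \ref{thm:path} therefore gives $\cE(\hat\theta(\hat\lambda))\le CK\bar\cE(\hat\lambda)$. So with a fixed number of folds, refitting costs at most a constant factor. $\triangle$
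\end{remark}

\subsection{Heuristics}

To see the origin of the threshold, take $\ts=0$, $\cE(\theta)=|\theta|^2/2$ and $\hat\theta_T=S_\lambda(\xi_T)$ with $\xi_T\sim N(0,\mathrm{Id}/n)$. Let $\xi_V$ equal $\vartheta\xi_T$ plus independent noise, and let $t=\lambda\sqrt n$ be large. A selected coordinate exceeds the threshold only by about $1/(t\sqrt n)$. It therefore adds about $1/(nt^2)$ to the excess risk, but lowers the validation loss by about $\vartheta/n$ through the term $\ip{\xi_V}{\hat\theta_T}$. If $\vartheta t^2>1$, each irrelevant regressor looks like an improvement. Since $t^2$ is of order $\log d$, this suggests the theorem.

In general the estimator has no closed form and $\xi_V$ is not independent of it. We treat $\ip{\xi_V}{h_T}$ as the derivative, in the direction $\xi_V$, of the optimal value of the training problem. Optimal values are convex in the score, and we show that they concentrate around a Gaussian expectation that depends only on the covariance of the score. The leakage is the derivative of this covariance.

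\section{Choice of Folds}\label{sec:folds}

Let $R_j=E[\varepsilon_0\varepsilon_jX_0X_j^T]$. In this section we assume that
\begin{equation}\label{eq:short}
\sum_{j\ge0}(1+j)\|R_j\|\le A,\qquad\Cov\Big(\sum_{i\le n}a_i\varepsilon_iX_i\Big)\succeq\frac{|a|^2}A\,\mathrm{Id}\quad\text{for all }a\in\R^n .
\end{equation}
We consider two $K$-fold schemes, $K\ge2$. For \emph{$b$-block folds}, where $Kb\le n$, the sample is cut into consecutive blocks of length $b$, which are dealt to the folds in turn. For \emph{shuffled folds}, each observation is assigned to a fold uniformly at random, independently of everything else. Call a scheme \emph{optimal} if $\bar\cE(\hat\lambda)/\min_\Lambda\bar\cE\to1$ in probability. Say that it \emph{fails} if the conclusion of Theorem \ref{thm:cv}(2) holds.

\begin{corollary}\label{cor:folds}
Suppose Assumptions \ref{as:model} and \ref{as:size} and \eqref{eq:short} hold, with $M\le n^{1-1/A}$.
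\begin{enumerate}
\item If $b/\log d\to\infty$, then $b$-block folds are optimal. Contiguous folds of nearly equal size are optimal even without the cap.
\item If $u^TR_ju\ge0$ and $u^TR_1u\ge|u|^2/A$ for all $u$ and $j$, then $b$-block folds with $b\le c\log d$ fail, and so do shuffled folds.
\item If $R_j=0$ for all $j\ge1$, then shuffled folds are optimal, and so are $b$-block folds for every $b$.
\end{enumerate}
If $K/\log^2d\to\infty$, the same statements hold for the refitted estimator.
\end{corollary}

\begin{proof}See Appendix \ref{app:folds}.\end{proof}

\begin{remark}
Short blocks can be repaired by short gaps. Delete from $T_k$ the points within distance $g$ of $V_k$, and suppose that $|T_k|\ge n/A$ still holds. The same proof gives $\vartheta^+\le Cb^{-1}\sum_{j>g}j\|R_j\|$. If $\|R_j\|$ decays geometrically, a gap of a large enough multiple of $\log\log d$ restores optimality, even for $b=1$. $\triangle$
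\end{remark}

{\small
\begin{thebibliography}{99}\setlength{\itemsep}{0pt}
\bibitem{Andrews} D. Andrews. Asymptotic optimality of generalized $C_L$, cross-validation, and generalized cross-validation in regression with heteroskedastic errors. \emph{J. Econometrics} 47, 1991.
\bibitem{Bellec} P. Bellec. The noise barrier and the large signal bias of the Lasso and other convex estimators. arXiv:1804.01230.
\bibitem{BK} P. Bellec and A. Kuchibhotla. First order expansion of convex regularized estimators. \emph{NeurIPS}, 2019.
\bibitem{BC} A. Belloni and V. Chernozhukov. $\ell_1$-penalized quantile regression in high-dimensional sparse models. \emph{Ann. Statist.} 39, 2011.
\bibitem{Berbee} H. Berbee. \emph{Random Walks with Stationary Increments and Renewal Theory}. Mathematisch Centrum, 1979.
\bibitem{BHK} C. Bergmeir, R. Hyndman and B. Koo. A note on the validity of cross-validation for evaluating autoregressive time series prediction. \emph{Comput. Statist. Data Anal.} 120, 2018.
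\bibitem{BLM} S. Boucheron, G. Lugosi and P. Massart. \emph{Concentration Inequalities}. Oxford, 2013.
\bibitem{BCN} P. Burman, E. Chow and D. Nolan. A cross-validatory method for dependent data. \emph{Biometrika} 81, 1994.
\bibitem{BN} P. Burman and D. Nolan. Data-dependent estimation of prediction functions. \emph{J. Time Ser. Anal.} 13, 1992.
\bibitem{Chatterjee} S. Chatterjee. A generalization of the Lindeberg principle. \emph{Ann. Probab.} 34, 2006.
\bibitem{CCK13} V. Chernozhukov, D. Chetverikov and K. Kato. Gaussian approximations and multiplier bootstrap for maxima of sums of high-dimensional random vectors. \emph{Ann. Statist.} 41, 2013.
\bibitem{CCK15} V. Chernozhukov, D. Chetverikov and K. Kato. Comparison and anti-concentration bounds for maxima of Gaussian random vectors. \emph{Probab. Theory Related Fields} 162, 2015.
\bibitem{CLC} D. Chetverikov, Z. Liao and V. Chernozhukov. On cross-validated Lasso in high dimensions. \emph{Ann. Statist.} 49, 2021.
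\bibitem{CS} D. Chetverikov and J. S{\o}rensen. Selecting penalty parameters of high-dimensional M-estimators using bootstrapping after cross-validation. arXiv:2104.04716.
\bibitem{ChuMarron} C.-K. Chu and J. Marron. Comparison of two bandwidth selectors with dependent errors. \emph{Ann. Statist.} 19, 1991.
\bibitem{DM} N. Deb and D. Mukherjee. Trade-off between dependence and complexity for nonparametric learning: an empirical process approach. arXiv:2401.08978.
\bibitem{GGWM} Y. Guo, S. Ghosh, H. Weng and A. Maleki. A note on the minimax risk of sparse linear regression. arXiv:2405.05344.
\bibitem{Hart} J. Hart. Kernel regression estimation with time series errors. \emph{J. Roy. Statist. Soc. B} 53, 1991.
\bibitem{LM} G. Lecu\'e and C. Mitchell. Oracle inequalities for cross-validation type procedures. \emph{Electron. J. Stat.} 6, 2012.
\bibitem{LS} G. Lecu\'e and Z. Shang. Sharp convergence rate of the estimation error of LASSO via the Feature Space Decomposition method. arXiv:2610.30622.
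\bibitem{Li} K.-C. Li. Asymptotic optimality for $C_p$, $C_L$, cross-validation and generalized cross-validation: discrete index set. \emph{Ann. Statist.} 15, 1987.
\bibitem{MM} L. Miolane and A. Montanari. The distribution of the Lasso: uniform control over sparse balls and adaptive parameter tuning. \emph{Ann. Statist.} 49, 2021.
\bibitem{Pouzo15} D. Pouzo. On the non-asymptotic properties of regularized M-estimators. arXiv preprint, 2015.
\bibitem{Pouzo24} D. Pouzo. Maximal inequalities for empirical processes under general mixing conditions. arXiv:2402.11394.
\bibitem{RR} A. Rabinowicz and S. Rosset. Cross-validation for correlated data. \emph{J. Amer. Statist. Assoc.} 117, 2022.
\bibitem{Racine} J. Racine. Consistent cross-validatory model-selection for dependent data: $hv$-block cross-validation. \emph{J. Econometrics} 99, 2000.
\bibitem{VDL} A. van der Vaart, S. Dudoit and M. van der Laan. Oracle inequalities for multi-fold cross validation. \emph{Statist. Decisions} 24, 2006.
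\bibitem{Yu} B. Yu. Rates of convergence for empirical processes of stationary mixing sequences. \emph{Ann. Probab.} 22, 1994.
\end{thebibliography}}

\appendix
\begin{center}{\Huge Appendix}\end{center}

Throughout, $\omega=n_\ast^{-1/2}$, so that $1/n\le\omega^2\le q/n$. Assumption \ref{as:size}(i) implies $\Delta=n^{o(1)}$. All error terms are uniform in the indices under consideration.

We use three standard results.
\begin{itemize}
\item \emph{Berbee's coupling} \cite{Berbee,Yu}. Any $N$ blocks of observations that are separated by at least $q$ indices can be replaced by independent blocks with the same laws, at the price of an event of probability at most $N\beta(q)$.
\item \emph{Bernstein's inequality} \cite[Theorem 2.10]{BLM}. If independent centered $W_l$ satisfy $\sum_lE|W_l|^j\le j!\,vB^{j-2}$ for all $j\ge2$, then $|\sum_lW_l|\le C(\sqrt{vz}+Bz)$ with probability at least $1-2e^{-z}$.
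\item \emph{The Efron--Stein inequality} \cite[Theorem 3.1]{BLM}. If $\zeta=\sum_l\zeta_l$ has independent terms, then $\Var f(\zeta)\le\sum_lE(f(\zeta)-f(\zeta-\zeta_l))^2$.
\end{itemize}

\section{Preliminary Bounds}

\begin{lemma}\label{lem:bern}
There is a sequence $(Z_i^\ast)_{i\le n}$, equal to $(Z_i)_{i\le n}$ outside an event of probability $n^{-4}$, with the following property. If $I\subseteq[n]$, $|a_i|\le1$, and $E|f(Z)|^j\le j!\,vB^{j-2}$ for all $j\ge2$, then with probability at least $1-4e^{-z}$,
\[
\Big|\sum_{i\in I}a_i\big(f(Z_i^\ast)-Ef(Z)\big)\Big|\le C\big(\sqrt{vq|I|z}+Bqz\big).
\]
\end{lemma}

\begin{proof}
Cut $[n]$ into blocks of length $q$. Apply Berbee's coupling to the odd blocks and to the even blocks. A block with $N\le q$ points of $I$ contributes a centered sum whose $j$th absolute moment is at most $(2N)^jE|f|^j\le j!\,(4qNv)(2qB)^{j-2}$. Now apply Bernstein's inequality to each of the two families.
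\end{proof}

By Assumption \ref{as:model}(ii), $D(Z,v)\le A(v^2+|v|1\{U\le|v|\})$. Conditioning on $X$ and using (i), we get for $|h|\le1$, $|u|=1$, $t\ge0$ and $j\ge1$,
\begin{equation}\label{eq:mom}
E\,D(Z,X^Th)^j\le j!\,C^j|h|^{j+1},\qquad E\big[|X^Tu|^j1\{U\le t+|X^Th|\}\big]\le j!\,C^j(t+|h|).
\end{equation}
Since $\cE(\ts+h)=E\,D(Z,X^Th)$, this bound, part (iii) and convexity give
\begin{equation}\label{eq:curv}
\cE(\ts+h)\le C|h|^2\ \text{ for }|h|\le1,\qquad\cE(\ts+h)\ge c\min\{|h|^2,|h|\}\ \text{ for all }h .
\end{equation}
Let $H_m=\{a\ts+\theta:a\in\R,\ |\theta|_0\le m\}$ and $e_m=\Delta m/n$.

\begin{lemma}\label{lem:unif}
W.p.a.1 the following hold for $I=[n]$, every $T_k$ and every $V_k$, for all $1\le m\le2n$, all $t\in[0,1]$, and all $h,u\in H_m$ with $|h|\le1$ and $|u|=1$:
\begin{enumerate}
\item[(a)] $\max_i|\varepsilon_i|\le C\sqrt L$, $\ \max_i|X_i^Tu|\le C\sqrt{mL}$, $\ |\ip{\xi_I}u|\le C(\sqrt{e_m}+e_m)$;
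\item[(b)] $P_I(X^Tu)^2\le C(1+e_m)$;
\item[(c)] $P_I\big[|X^Tu|\,1\{U\le t+|X^Th|\}\big]\le C(t+|h|+e_m)$;
\item[(d)] $|P_ID(Z,X^Th)-\cE(\ts+h)|\le C(|h|+e_m)^{3/2}e_m^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $H_m$ is a union of at most $d^m$ subspaces of dimension at most $m+1$. Take $d^{-5}$-nets of their unit balls and spheres, and a grid of mesh $n^{-4}$ for $t\in[0,2]$. There are at most $e^{CmL}$ triples $(h,u,t)$. Apply Lemma \ref{lem:bern} with $z=C'mL$, using \eqref{eq:mom} and $qz/|I|\le Ce_m$. For the maxima in (a) use sub-Gaussian tails. A union bound gives all the statements on the nets.

Parts (a) and (b) bound seminorms of $u$, so they extend from the nets to the spheres. By (a), moving $h$ or $u$ to its net point changes each $X_i^Th$ or $X_i^Tu$ by at most $n^{-4}$. For (c), this is absorbed by moving $t$ up to a grid point in $[t+n^{-4},t+2n^{-4}]$. For (d), $D(Z_i,\cdot)$ is $n$-Lipschitz on the range in question and $\cE$ is $C$-Lipschitz on the unit ball around $\ts$. So the change is at most $Cn^{-3}\le e_m^2$.
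\end{proof}

Every subgradient of $h\mapsto P_ID(Z,X^Th)$ has the form $\Psi=P_I[wX]$, where $w_i$ is a subgradient of $D(Z_i,\cdot)$ at $X_i^Th$. By Assumption \ref{as:model}(ii), (b) and (c), there is a constant $C_1\ge1$ such that, for $m\le2n$,
\begin{equation}\label{eq:S1}
|\ip\Psi u|\le C_1(|h|+e_m)|u|\qquad\text{if }h,u\in H_m,\ |h|\le1 .
\end{equation}
We also need a cruder bound for less sparse $h$:
\begin{equation}\label{eq:S2}
\|\Psi\|_{(m)}\le C\big((\Delta|h|^2)^{1/4}+e_m\big)\qquad\text{if }h\in H_{2n},\ \Delta|h|^2\le1 .
\end{equation}
For $h=0$ this is \eqref{eq:S1}. Otherwise put $t=(\Delta|h|^2)^{1/4}$. Then $|w|\le A(2|X^Th|/t+1\{U\le t\})$, and $P_I(X^Th)^2\le Ct^4$ by (b). Apply the Cauchy--Schwarz inequality and (b) to the first term, and (c) to the second.

\section{Gaussian Approximation and the Shape of the Score}

By Jensen's inequality, if $\Phi$ is convex then $E\,\Phi(N(0,\Sigma))$ is non-decreasing in $\Sigma$ for the order $\preceq$. We call this \emph{monotonicity in the covariance}.

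\begin{lemma}\label{lem:univ}
Let $1\ll m_0\le m_1\ll n$. There is a sequence $\delta\ll1$ with the following property. Let $m_0\le m\le m_1$. Let $\cS$ be a non-empty set of vectors of norm at most $x$, any two of which differ in at most $2m$ coordinates. Let $\pi:\cS\to\R$ be bounded, and put
\[
\Phi(y)=\sup_{h\in\cS}\{\ip yh-\pi(h)\}.
\]
If $\zeta=n^{-1}\sum_{i\le n}a_i\varepsilon_iX_i$ with $|a|_\infty\le\Delta$, and $\Gamma\sim N(0,\Cov\zeta)$, then
\[
E\big|\Phi(\zeta)-E\Phi(\Gamma)\big|\le\delta x\sqrt{m/n}.
\]
\end{lemma}

By Markov's inequality, for any family of $\tO(1)$ such functionals, w.p.a.1 all the deviations are at most $\sqrt\delta\,x\sqrt{m/n}$. We always use the lemma in this form.

\begin{proof}
Let $p=\min\{m_0,n/m_1\}^{1/20}$, so that $1\ll p\le n^{1/40}$. Lemma \ref{lem:bern} gives $E\ip\zeta u^2=\tO(1/n)$ for $|u|=1$. Here and below, an event of probability $n^{-4}$ on which a coupling fails contributes $\tO(n^{-2})$ to such moments, by the Cauchy--Schwarz inequality.

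Translating $\cS$ by one of its points changes $\Phi(\zeta)$ by a centered term of size $\tO(x/\sqrt n)\ll x\sqrt{m/n}$, and does not change $E\Phi(\Gamma)$. After rescaling, we may thus assume that $\cS$ consists of $2m$-sparse vectors of norm at most one, and that $x=1$. Then $|\Phi(y)-\Phi(y')|\le\sqrt{2m}\,|y-y'|_\infty$. We show that each of the following steps costs $\tO(p^{-1/2}\sqrt{m/n})$.

\medskip
\textsc{Step 1.} Cut $[n]$ into blocks of length $q\lceil p^2\rceil$ separated by gaps of length $q$; the last piece may be shorter. The gaps contain at most $n/p^2$ points. Delete them and couple the blocks with independent copies. This turns $\zeta$ into a sum $\zeta'=\sum_l\zeta_l$ of at most $n$ independent centered vectors. By Lemma \ref{lem:bern} applied to the gaps,
\[
E|\zeta-\zeta'|_\infty=\tO\big(1/(p\sqrt n)\big),\qquad\sup_{|u|=1}E\ip{\zeta-\zeta'}u^2=\tO\big(1/(p^2n)\big).
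\]
The first bound controls $E|\Phi(\zeta)-\Phi(\zeta')|$. The second gives $\|\Cov\zeta-\Cov\zeta'\|\le\epsilon$ with $\epsilon=\tO(1/(pn))$. Let $\Gamma'\sim N(0,\Cov\zeta')$. Each of the two covariances is at most the other plus $\epsilon\,\mathrm{Id}$. Monotonicity in the covariance therefore gives $|E\Phi(\Gamma)-E\Phi(\Gamma')|\le C\sqrt{m\epsilon L}$.

\medskip
\textsc{Step 2.} Round the coordinates of the points of $\cS$ towards zero to multiples of $d^{-2}$. Give each rounded point the infimum of $\pi$ over its preimage. This changes $\Phi(y)$ by at most $2|y|_\infty/n$ and leaves at most $e^{CmL}$ points. With $\kappa=p\sqrt{mn}$, the soft maximum
\[
f(y)=\kappa^{-1}\log\sum_h\exp\big(\kappa(\ip yh-\pi(h))\big)
\]
over these points differs from their maximum by at most $CmL/\kappa=CLp^{-1}\sqrt{m/n}$.

\medskip
\textsc{Step 3.} Let $\chi$ be either $\zeta_l$ or a centered Gaussian vector with the same covariance. For $|h|\le1$, the variable $\ip\chi h$ has sub-exponential norm at most some $B=\tO(p^2/n)$, and $\kappa B=\tO(p^{-7})\to0$. Fix $y$. Let $[\cdot]$ denote the average over $h$ with weights proportional to $\exp(\kappa(\ip yh-\pi(h)))$, and let $W=\kappa\ip\chi h$. Then $\kappa(f(y+\chi)-f(y))=\psi(1)$, where $\psi(t)=\log[e^{tW}]$. Since $1/[e^{tW}]\le[e^{-tW}]$, for $t\in[0,1]$ we have
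\[
|\psi'(t)|\le\big[|W|e^{|W|}\big]\big[e^{|W|}\big],\qquad|\psi'''(t)|\le8\big[|W|^3e^{|W|}\big]\big[e^{|W|}\big].
\]
By the Cauchy--Schwarz and Jensen inequalities, the first bound has second moment at most $C(\kappa B)^2$, and the second has mean at most $C(\kappa B)^3$. Moreover $E\psi'(0)=0$, and $E\psi''(0)$ depends on $\chi$ only through its covariance. Replacing the $\zeta_l$ by Gaussian vectors one at a time thus gives
\[
|Ef(\zeta')-Ef(\Gamma')|\le Cn\kappa^2B^3=\tO(p^8m/n)=\tO\big(p^{-2}\sqrt{m/n}\big).
\]
The Efron--Stein inequality gives $\Var f(\zeta')\le CnB^2=\tO(p^4/n)=\tO(p^{-16}m/n)$.
\end{proof}

\begin{lemma}\label{lem:gauss}
Let $\Gamma\sim N(0,\Sigma)$ with $c\omega^2\mathrm{Id}\preceq\Sigma\preceq C\omega^2\mathrm{Id}$. Let $N(\lambda)=\#\{j:|\Gamma_j|>\lambda\}$, $\mu(\lambda)=EN(\lambda)$, $t=\lambda/\omega$ and $r=\omega/t$.
\begin{enumerate}
\item[(a)] If $\mu(\lambda)\ge1$, then $\mathbf P(N(\lambda)\ge\mu(\lambda)/2)\ge c$.
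\item[(b)] If $t\ge1$ and $v\ge0$, then $e^{-Cv(1+v)}\mu(\lambda)\le\mu(\lambda+vr)\le e^{-cv}\mu(\lambda)$, and $E|S_{\lambda+vr}(\Gamma)|^2\le Ce^{-cv}r^2\mu(\lambda)$.
\item[(c)] If $1\le\mu(\lambda)=o(d)$, then $c\log(d/\mu(\lambda))\le t^2\le CL$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $Q$ be the correlation matrix of $\Gamma$, so $\|Q\|\le C$. Expand each indicator in orthonormal Hermite polynomials, and let $a_l\in\R^d$ collect the coefficients of degree $l$. Then $\Var N=\sum_{l\ge1}a_l^TQ^{\circ l}a_l$, where $Q^{\circ l}$ is the entrywise power. An entrywise product with a correlation matrix does not increase the operator norm. Hence $\Var N\le\|Q\|\sum_{l\ge1}|a_l|^2\le C\mu$, and the Paley--Zygmund inequality applies.

(b) The standard normal hazard rate at $z\ge0$ lies between $z$ and $z+1$. Integrating it gives the bounds on $\mu$. The last claim follows from $E|S_{\lambda'}(\Gamma)|^2=\int_0^\infty2z\,\mu(\lambda'+z)\,dz$.

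(c) This follows from $de^{-C(1+t^2)}\le\mu(\lambda)\le2de^{-ct^2}$.
\end{proof}

Call $y\in\R^d$ \emph{$m$-flat} if $|y_j|=|y|_\infty$ for at least $m$ indices $j$. The next lemma says that the score is far from every flat vector.

\begin{lemma}\label{lem:flat}
There is $\gamma>0$, depending only on $A$, such that for any integers $1\ll m_0\le m_1\ll n$ the following holds w.p.a.1. For all $I\in\{[n],T_1,\dots,T_K\}$, all $m_0\le m\le m_1$ and all $m$-flat $y$,
\[
\|\xi_I-y\|_{(m)}\ge\gamma\omega\sqrt{m/L}.
\]
\end{lemma}

\begin{proof}
An $m$-flat vector is $m'$-flat for $m'\le m$, so it suffices to treat $m=2^im_0$. Let
\[
\Phi_\lambda(y)=\max_{|J|\le m}\sum_{j\in J}(|y_j|-\lambda).
\]
This functional has the form required in Lemma \ref{lem:univ}, with $x=\sqrt m$, and it is $\sqrt m$-Lipschitz for $\|\cdot\|_{(m)}$. Let $\Gamma\sim N(0,\Cov\xi_I)$ and choose $\lambda$ with $\mu(\lambda)=m/2$. By Lemma \ref{lem:gauss}, $r\ge c\omega/\sqrt L$ and
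\[
E\Phi_{\lambda+r}(\Gamma)\ge r\,E\min\{m,N(\lambda+2r)\}\ge crm,\qquad E\Phi_\lambda(\Gamma)-E\Phi_{\lambda+r}(\Gamma)\le r\mu(\lambda)=rm/2 .
\]
By Lemma \ref{lem:univ}, the values at $\xi_I$ satisfy the same inequalities up to $o(rm)$.

If $y$ is $m$-flat, then $\Phi_\lambda(y)=m(|y|_\infty-\lambda)_+$. So either $\Phi_{\lambda+r}(y)=0$ or $\Phi_\lambda(y)-\Phi_{\lambda+r}(y)=rm$. In both cases one of the two functionals differs by at least $crm$ between $y$ and $\xi_I$. Hence $\|\xi_I-y\|_{(m)}\ge cr\sqrt m$.
\end{proof}

\section{Proof of Theorem \ref{thm:path}}\label{app:path}

We may assume $x_1\ge x_0$. Let $\bar x=\Delta x_1$, $m_0=\lceil n_\ast x_0^2\rceil$ and $m_1=\lfloor n\sqrt{\bar x}\rfloor$. Then $1\ll m_0\le m_1\ll n$. We work on the events of Lemmas \ref{lem:unif} and \ref{lem:flat}, where the argument is deterministic. Fix $I$ and $\lambda$ and drop them from the notation. For any $\theta$ write $h=\theta-\ts$. Up to a constant,
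\begin{equation}\label{eq:F}
F(\theta)=-\ip\xi h+P_ID(Z,X^Th)+\lambda|\theta|_1 .
\end{equation}

If $|\theta|_0\ge m$ and $g\in\partial|\theta|_1$, then $\lambda g$ is $m$-flat. So Lemma \ref{lem:flat} gives, for $m_0\le m\le m_1$,
\begin{equation}\label{eq:sparse}
g\in\partial|\theta|_1\ \text{ and }\ \|\xi-\lambda g\|_{(m)}<\gamma\omega\sqrt{m/L}\quad\Longrightarrow\quad|\theta|_0<m .
\end{equation}
Define
\[
m(x)=\big\lceil(8C_1/\gamma)^2Ln_\ast x^2\big\rceil .
\]
For $x_0\le x\le\bar x$ we have $m_0\le m(x)\ll m_1$ and $e_{m(x)}=\tO(x^2)\ll x$. Also $e_m\ll\sqrt{m/n}$ for $m\le m_1$. Hence
\begin{equation}\label{eq:room}
3C_1(x+e_m)<\gamma\omega\sqrt{m/L}\qquad\text{for }m(x)\le m\le m_1 .
\end{equation}
Every $\theta$ satisfies $s_\ast\le|\theta|_0+n|h|^2$, while $m(x_0)+nx_0^2<s_\ast$. Hence
\begin{equation}\label{eq:floor}
\text{no }\theta\text{ has both }|\theta|_0\le m(x_0)\text{ and }|h|\le x_0 .
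\end{equation}

Let $\theta_0=S_\lambda(\ts+\xi)$ and $h_0=\theta_0-\ts$, so that $\rho=|h_0|$. Then $\lambda g_0=\xi-h_0$ for some $g_0\in\partial|\theta_0|_1$. By \eqref{eq:sparse}--\eqref{eq:floor},
\begin{equation}\label{eq:soft}
\rho\le\bar x\quad\Longrightarrow\quad\rho>x_0\ \text{ and }\ |\theta_0|_0<m(\rho).
\end{equation}

\medskip
\textsc{Step 1: a small error forces sparsity.} Let $x_0\le x\le\bar x$, and let $\theta$ be $2n$-sparse with $|h|\le x$. Suppose $\lambda g=\xi-\Psi-a$, where $g\in\partial|\theta|_1$, $\Psi$ is a subgradient of $P_ID$ at $h$, and $\|a\|_{(m)}\le2C_1(x+e_m)$ for $m(x)\le m\le m_1$. We claim that $|\theta|_0<m(x)$.

By \eqref{eq:S2}, $\|\Psi+a\|_{(m_1)}=\tO(\sqrt{\bar x})\ll\sqrt{m_1/n}$. So $|\theta|_0<m_1$ by \eqref{eq:sparse}. Suppose $m=|\theta|_0\ge m(x)$. Then $h\in H_m$, and \eqref{eq:S1} gives $\|\Psi+a\|_{(m)}\le3C_1(x+e_m)$. By \eqref{eq:room} and \eqref{eq:sparse}, $|\theta|_0<m$, a contradiction.

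\medskip
\textsc{Step 2: $\rho\le C|h|$.} Let $\theta=\hat\theta_I(\lambda)$ and suppose $x=|h|\le\bar x$. The optimality condition is $\lambda g=\xi-\Psi$. Step 1 with $a=0$ and \eqref{eq:floor} show that $x>x_0$ and $|\theta|_0<m:=m(x)$. Now
\[
\theta=S_\lambda(\theta+\lambda g)=S_\lambda(\ts+\xi+h-\Psi),
\]
so $|\theta_{0j}-\theta_j|\le|h_j|+|\Psi_j|$ for every $j$. Thus $\|h_0\|_{(m)}\le2x+C_1(x+e_m)$, and \eqref{eq:room} and \eqref{eq:sparse} give $|\theta_0|_0<m$. So $\theta_0-\theta$ is $2m$-sparse, and $\rho\le2x+\|\Psi\|_{(2m)}\le Cx$.

It remains to show that $\rho\le Cx_1$ implies $|h|\le C\rho$. We assume $\rho\le Cx_1$ from now on.

\medskip
\textsc{Step 3: a forbidden range of errors.} Let $\Psi_0$ be a subgradient of $P_ID$ at $h_0$. For $\alpha\in[0,1]$ let
\[
F_\alpha(\theta)=F(\theta)+(1-\alpha)\ip{h_0-\Psi_0}\theta .
\]
Then $F_1=F$, and $\theta_0$ minimizes $F_0$ because $-\xi+\Psi_0+\lambda g_0+h_0-\Psi_0=0$.

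Let $\theta$ be a $2n$-sparse minimizer of $F_\alpha$ with $|h|\le\bar x$, and let $x=\max\{|h|,\rho\}$. Its optimality condition is $\lambda g=\xi-\Psi-a$ with $a=(1-\alpha)(h_0-\Psi_0)$. By \eqref{eq:soft} and \eqref{eq:S1}, Step 1 applies. So $h$, $h_0$ and $h-h_0$ lie in $H_{2m(x)}$. Subgradients are monotone, so $\ip{g-g_0}{h-h_0}\ge0$. With \eqref{eq:S1} this gives
\[
\ip\Psi h\le\ip\Psi{h_0}+\ip{\alpha h_0+(1-\alpha)\Psi_0}{h-h_0}\le Cx\rho+o(x^2).
\]
On the other hand, convexity, Lemma \ref{lem:unif}(d) and \eqref{eq:curv} give
\[
\ip\Psi h\ge P_ID(Z,X^Th)\ge c|h|^2-o(x^2).
\]
Therefore $|h|\le C\rho\le\bar x/2$. In particular, no $2n$-sparse minimizer of any $F_\alpha$ has $\bar x/2<|h|\le\bar x$.

\medskip
\textsc{Step 4: continuation.} Let $\mathcal A$ be the set of $\alpha\in[0,1]$ for which $F_\alpha$ has an $n$-sparse minimizer with $|h|\le\bar x/2$. It contains $0$, and it is closed by compactness.

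It is also open. Suppose $\alpha\in\mathcal A$, with minimizer $\theta$, and $\alpha_j\to\alpha$ with $\alpha_j\notin\mathcal A$. Then $\alpha_j>0$, so $F_{\alpha_j}=\alpha_jF+(1-\alpha_j)F_0$ is coercive and has an $n$-sparse minimizer $\theta^j$. By Step 3, $|\theta^j-\ts|>\bar x$. The point of the segment $[\theta,\theta^j]$ at distance $\bar x$ from $\ts$ is $2n$-sparse, and by convexity its $F_{\alpha_j}$-value is at most $F_{\alpha_j}(\theta)$. A limit of such points is a $2n$-sparse minimizer of $F_\alpha$ at distance $\bar x$ from $\ts$. This contradicts Step 3.

Hence $1\in\mathcal A$. If $\hat\theta_I(\lambda)$ were farther than $\bar x$ from $\ts$, the segment joining it to the minimizer just found would consist of $2n$-sparse minimizers and would cross the forbidden range. So Step 3 applies to $\hat\theta_I(\lambda)$ and gives $|h|\le C\rho$. Together with Step 2 this proves the theorem, with the sparsity bound $|\hat\theta_I(\lambda)|_0<m(|h|)$. \qed

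\section{Proof of Theorem \ref{thm:cv}}\label{app:cv}

Let $x_1=(M/n)^{1/4}$, so that $\sqrt{M/n}\ll x_1\ll1$. We use Theorem \ref{thm:path} and the displays of Appendix \ref{app:path} with $\Delta x_1$ in place of $x_1$. Write $h_k=h_{T_k}(\lambda)$ and $\Sigma_k=\Cov\xi_{T_k}$. Up to a term free of $\lambda$, the criterion is $\CV=K^{-1}\sum_k\CV_k$, where
\[
\CV_k(\lambda)=P_{V_k}D(Z,X^Th_k)-\ip{\xi_{V_k}}{h_k}.
\]

\medskip
\textsc{Step 1: the best penalty level.} For real $a,y$ we have $|S_\lambda(a+y)-a|\le2\min\{|a|,\lambda\}+(|y|-\lambda)_+$. So for $\lambda=\tO(n^{-1/2})$,
\begin{equation}\label{eq:rho}
\rho_I(\lambda)\le|S_\lambda(\xi_I)|+\tO\big(\sqrt{s_\ast/n}\big).
\end{equation}
For a grid point in $[\Delta/\sqrt n,2\Delta/\sqrt n]$, Lemma \ref{lem:unif}(a) gives $S_\lambda(\xi_I)=0$. By Theorem \ref{thm:path} and \eqref{eq:curv},
\begin{equation}\label{eq:oracle}
\min_\Lambda\bar\cE(\lambda)=\tO(s_\ast/n),\qquad\min_\Lambda\cE(\hat\theta(\lambda))=\tO(s_\ast/n).
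\end{equation}

\medskip
\textsc{Step 2: the cross term as a derivative.} Let $\lambda\in\Lambda$, and let $x=2^ix_0\le2x_1$ with $i\ge0$ an integer. Define
\[
\cS_x=\{h:|\ts+h|_0\le m(x),\ |h|\le x\},\qquad\pi(h)=\cE(\ts+h)+\lambda|\ts+h|_1 .
\]
We consider only those $x$ for which $\cS_x$ is non-empty. Let $\Phi$ be the corresponding functional of Lemma \ref{lem:univ}, and let $G(\Sigma)=E\,\Phi(N(0,\Sigma))$. Put $\eta=\Delta^{-3}$ and $\Sigma_k^\pm=\Cov(\xi_{T_k}\pm\eta\xi_{V_k})$. We claim that there is $\epsilon\ll1$ such that w.p.a.1, for all $k$, $\lambda$ and $x$ with $|h_k|\le x$,
\begin{gather}
|P_{V_k}D(Z,X^Th_k)-\cE(\ts+h_k)|\le\epsilon x^2,\label{eq:quad}\\
\pm\ip{\xi_{V_k}}{h_k}\le\eta^{-1}\big(G(\Sigma_k^\pm)-G(\Sigma_k)\big)+\epsilon x^2 .\label{eq:cross}
\end{gather}

Indeed, $h_k\in\cS_x$ by Theorem \ref{thm:path}. On $\cS_x$ the error in Lemma \ref{lem:unif}(d) is $\tO(x^{5/2})\ll x^2$. This gives \eqref{eq:quad}. With \eqref{eq:F} it also shows that $h_k$ attains the supremum defining $\Phi(\xi_{T_k})$ up to $\tO(x^{5/2})$. Using $h_k$ as a candidate in $\Phi(\xi_{T_k}\pm\eta\xi_{V_k})$, we get
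\[
\pm\eta\ip{\xi_{V_k}}{h_k}\le\Phi(\xi_{T_k}\pm\eta\xi_{V_k})-\Phi(\xi_{T_k})+\tO(x^{5/2}).
\]
There are $\tO(1)$ triples $(k,\lambda,x)$, and $x\sqrt{m(x)/n}=\tO(x^2)$. So Lemma \ref{lem:univ} yields \eqref{eq:cross}.

Assumption \ref{as:var} gives $\Cov\xi_{V_k}\preceq CK\Sigma_k$. By the definition of leakage,
\begin{equation}\label{eq:covpm}
\Sigma_k^\pm\preceq(1+2\eta\vartheta^++C\eta^2K)\Sigma_k,\qquad\Sigma_k^-\preceq(1-2\eta\vartheta^-+C\eta^2K)\Sigma_k .
\end{equation}

\medskip
\textsc{Step 3: proof of part 1 with the cap.} Let $\Gamma\sim N(0,\Sigma_k)$. Centering $\cS_x$ at one of its points shows that
\[
E\sup_{h\in\cS_x}\ip\Gamma h\le2x\sqrt{2m(x)}\,E|\Gamma|_\infty\le CLx^2 .
\]
Hence $G((1+a)\Sigma_k)-G(\Sigma_k)\le CaLx^2$ for $a\ge0$. If $|h_k|\le x_1$, then $|h_k|\ge x_0$, and we may take $x\in[|h_k|,2|h_k|]$. Since $\eta KL\to0$, \eqref{eq:quad}--\eqref{eq:covpm}, monotonicity in the covariance and \eqref{eq:curv} give
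\begin{equation}\label{eq:near}
|\CV_k(\lambda)-\cE(\ts+h_k)|\le\big(C\vartheta^+L+o(1)\big)\,\cE(\ts+h_k)\qquad\text{if }|h_k|\le x_1 .
\end{equation}

Now let $|h_k|>x_1$, and let $\lambda$ respect the cap, so that $h_k\in H_M$. Put $\bar h=h_k/\max\{1,|h_k|\}$. Convexity and Lemma \ref{lem:unif}(d) give
\[
P_{V_k}D(Z,X^Th_k)\ge\max\{1,|h_k|\}\,P_{V_k}D(Z,X^T\bar h)\ge c\min\{|h_k|^2,|h_k|\}\ge cx_1|h_k| .
\]
Lemma \ref{lem:unif}(a) gives $|\ip{\xi_{V_k}}{h_k}|\le C\sqrt{e_M}\,|h_k|=o(x_1|h_k|)$. Therefore
\begin{equation}\label{eq:far}
\CV_k(\lambda)\ge cx_1^2\qquad\text{if }|h_k|>x_1 .
\end{equation}

Choose the constant in part 1 so that the factor in \eqref{eq:near} is at most $1/2$. Let $\lambda^\ast$ minimize $\bar\cE$ over $\Lambda$. By \eqref{eq:oracle}, all $|h_k|^2$ are $\tO(s_\ast/n)$ at $\lambda^\ast$. By Theorem \ref{thm:path}, $\lambda^\ast$ respects the cap. So $\CV(\hat\lambda)\le\CV(\lambda^\ast)=\tO(s_\ast/n)\ll x_1^2$. All $\CV_k(\hat\lambda)$ are non-negative by \eqref{eq:near} and \eqref{eq:far}. Hence \eqref{eq:far} forces $|h_k|\le x_1$ at $\hat\lambda$ for every $k$. Applying \eqref{eq:near} at $\hat\lambda$ and at $\lambda^\ast$ proves the claim.

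\medskip
\textsc{Step 4: removing the cap.} The cap was needed only for \eqref{eq:far}. Let $V_k$ be an interval, and let $V_k'$ be $V_k$ without $q$ points at each end. The joint law of the data on $T_k$ and on $V_k'$ is within $3\beta(q)$ of the product law in total variation. So we may treat them as independent and condition on the former, which fixes $h_k$ and $\bar h$ for every $\lambda\in\Lambda$. Lemma \ref{lem:bern} with $z=CL$, together with \eqref{eq:mom}, shows that w.p.a.1, for all $k$ and $\lambda$ with $|h_k|>x_1$,
\[
P_{V_k'}D(Z,X^T\bar h)\ge c|\bar h|^2,\qquad|\ip{\xi_{V_k'}}{h_k}|=\tO(n^{-1/2})|h_k| .
\]
On the $2q$ remaining points $D\ge0$, and $|\varepsilon_iX_i^Th_k|\le CL\sqrt n\,|h_k|$ by Lemma \ref{lem:unif}(a) with $m=n$. So they lower $\CV_k$ by at most $\tO(n^{-1/2})|h_k|$. This proves \eqref{eq:far} for all $\lambda\in\Lambda$.

\medskip
\textsc{Step 5: proof of part 2.} We exhibit a grid point at which the criterion is substantially negative.

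Let $\mu_k$ be the function $\mu$ of Lemma \ref{lem:gauss} for $\Sigma_k$, and let $M'=M/\Delta^2$. Solve $\max_k\mu_k(\lambda')=M'$ and take $\lambda\in\Lambda\cap[\lambda',(1+1/L)\lambda']$. By Lemma \ref{lem:gauss}(b,c), such a point exists, and $t=\lambda/\omega$ satisfies
\[
t\to\infty,\qquad c\log(d/M)\le t^2\le CL,\qquad cM'\le\max_k\mu_k(\lambda)\le M' .
\]
Put $r=\omega/t$, $z_k=r^2\mu_k(\lambda)$ and $z=\max_kz_k$. Then $z$ is within a factor $\Delta^C$ of $M/n$. Take $x=2^ix_0$ with $\Delta z\le x^2\le4\Delta z$. Then $x_0\ll x\ll x_1$ and $m(x)\ge c\Delta M'$. Below, $\iota$ denotes any non-negative quantity that is $\ll z$, such as $\tO(s_\ast/n)$ or $\epsilon x^2$.

\emph{The error at $\lambda$.} We have $\|S_\lambda(y)\|_{(m)}=\sup\{\ip yu-\lambda|u|_1:|u|_0\le m,\ |u|\le1\}$. So Lemmas \ref{lem:univ} and \ref{lem:gauss}(b) give
\[
\|S_\lambda(\xi_{T_k})\|_{(m(x))}^2\le Cz_k+\iota\le x^2 .
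\]
By \eqref{eq:sparse} and \eqref{eq:room}, applied to $\theta=S_\lambda(\xi_{T_k})$ and $\lambda g=\xi_{T_k}-\theta$, this vector is $m(x)$-sparse. The bound therefore holds for its full Euclidean norm. By \eqref{eq:rho} and Theorem \ref{thm:path},
\begin{equation}\label{eq:hk}
|h_k|^2\le Cz_k+\iota\le x^2,\qquad|\hat\theta_{T_k}(\lambda)|_0\le CLn_\ast z\le M .
\end{equation}
In particular, $\lambda$ respects the cap.

\emph{The growth of $G$.} Let $\theta^\circ$ keep the coordinates of $\ts$ that exceed $n^{-1/2}$ in absolute value, and be zero elsewhere. Then $|\theta^\circ|_0\le s_\ast$ and $|\theta^\circ-\ts|^2\le s_\ast/n$. Write $\ts+h=\theta^\circ+v$. For $\Gamma\sim N(0,\Sigma_k)$, the function
\[
f(a)=G(a^2\Sigma_k)+\lambda|\theta^\circ|_1=E\sup_v\big\{a\ip\Gamma v-\cE(\theta^\circ+v)-\lambda(|\theta^\circ+v|_1-|\theta^\circ|_1)\big\}
\]
is convex in $a$. The supremum runs over vectors of norm at most $2x$, and includes all $v$ with $|v|_0\le m(x)/2$ and $|v|\le x/2$. Over its whole range,
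\[
c|v|^2-\iota\le\cE(\theta^\circ+v)\le C|v|^2+\iota,\qquad|v|_1-2\sqrt{s_\ast}\,|v|\le|\theta^\circ+v|_1-|\theta^\circ|_1\le|v|_1 .
\]
The lower bounds give $f(a)\le C\,E|S_\lambda(a\Gamma)|^2+\iota$. Take $a=1-B/t^2$ for a constant $B$. Then $\lambda/a\ge\lambda+Br$, so Lemma \ref{lem:gauss}(b) gives
\[
f(1-B/t^2)\le Ce^{-cB}z_k+\iota .
\]
To bound $f(1)$ from below, select $N'=\min\{N(\lambda+r),\lceil\mu_k(\lambda)\rceil\}$ coordinates with $|\Gamma_j|>\lambda+r$. Let $v_j=c'r\operatorname{sign}(\Gamma_j)$ on them and $v_j=0$ elsewhere, where $c'$ is a small constant. This $v$ is in the range and has value at least $cr^2N'-\iota$. If $\mu_k(\lambda+r)\ge1$, then $EN'\ge c\mu_k(\lambda)$ by Lemma \ref{lem:gauss}(a,b). Otherwise $z_k\le Cr^2\ll z$. In both cases $f(1)\ge cz_k-\iota$. Fixing $B$ large enough, we obtain
\begin{equation}\label{eq:growth}
f(1)-f(1-B/t^2)\ge cz_k-\iota .
\end{equation}

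\emph{The criterion at $\lambda$.} By hypothesis $\vartheta^-\ge1/L$, and $\vartheta^-\le C\sqrt K$ by the Cauchy--Schwarz inequality. Put $a_1=\eta\vartheta^-/2$. Then $a_1\le B/t^2$, and \eqref{eq:covpm} gives $\Sigma_k^-\preceq(1-a_1)^2\Sigma_k$. By \eqref{eq:cross}, monotonicity in the covariance, convexity of $f$ and \eqref{eq:growth},
\[
\ip{\xi_{V_k}}{h_k}\ge\frac{f(1)-f(1-a_1)}\eta-\iota\ge\frac{a_1t^2}{\eta B}\big(f(1)-f(1-B/t^2)\big)-\iota\ge c\vartheta^-t^2z_k-\iota .
\]
With \eqref{eq:quad} and \eqref{eq:hk}, this yields $\CV_k(\lambda)\le(C-c\vartheta^-t^2)z_k+\iota$. If the constant in part 2 is large enough, the right side is at most $-z_k+\iota$. Hence $\CV(\hat\lambda)\le\CV(\lambda)\le-z/(2K)$, with or without the cap.

\emph{The error at $\hat\lambda$.} Since $D\ge0$, some $k$ has $\ip{\xi_{V_k}}{h_k}\ge z/(2K)$ at $\hat\lambda$. Either $|h_k|\ge\Delta^{-1}\sqrt{M/n}$, or Theorem \ref{thm:path} shows that $h_k\in H_M$. In the second case, Lemma \ref{lem:unif}(a) gives $C\sqrt{e_M}\,|h_k|\ge z/(2K)$. In both cases $|h_k|\ge\Delta^{-C}\sqrt{M/n}$. Now \eqref{eq:curv} and \eqref{eq:oracle} prove part 2.

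\medskip
\textsc{Step 6: proof of part 3.} We show that w.p.a.1, uniformly in $k$ and $\lambda$,
\begin{equation}\label{eq:refit}
x:=\min\{|h_{[n]}(\lambda)|,|h_k|\}\le x_1\quad\Longrightarrow\quad\cE(\hat\theta_{T_k}(\lambda))=(1+o(1))\,\cE(\hat\theta(\lambda)).
\end{equation}
Let $\zeta=\xi_{[n]}-\xi_{T_k}$. By Assumption \ref{as:var}, $\|\Cov\zeta\|\le C\sigma^2(n-|T_k|)/n^2=o(\omega^2/L^2)$. Apply Lemma \ref{lem:univ} to $\Phi=\|\cdot\|_{(m)}$ along a dyadic sequence of $m$. It gives $\|\zeta\|_{(m)}=o(\omega\sqrt{m/L})$ for $m(x_0)\le m\le m(\Delta x_1)$. In particular $\|\zeta\|_{(m)}=o(x)$ whenever $m=O(m(x))$.

By Theorem \ref{thm:path} and \eqref{eq:soft}, one of the vectors $S_\lambda(\ts+\xi_{[n]})$ and $S_\lambda(\ts+\xi_{T_k})$ is within $Cx$ of $\ts$ and is $m$-sparse, where $m=m(Cx)$. The other differs from it by at most $|\zeta_j|$ in coordinate $j$, so its error has $\|\cdot\|_{(m)}$-norm at most $2Cx$. By \eqref{eq:sparse} and \eqref{eq:room} it is $m$-sparse too, and hence within $2Cx$ of $\ts$. By Theorem \ref{thm:path}, both $\theta=\hat\theta(\lambda)$ and $\theta'=\hat\theta_{T_k}(\lambda)$ are therefore $O(m(x))$-sparse and within $O(x)$ of $\ts$.

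Compare each of $\theta$ and $\theta'$, in its own objective, with the midpoint $\bar\theta$, and add the two inequalities. By \eqref{eq:F}, Lemma \ref{lem:unif}(d) and convexity of $|\cdot|_1$,
\[
\cE(\theta)+\cE(\theta')-2\cE(\bar\theta)\le\tfrac12\ip\zeta{\theta-\theta'}+o(x^2)=o(x^2).
\]
Assumption \ref{as:model}(iii) gives $|\theta-\theta'|=o(x)$. By convexity and \eqref{eq:curv}, $\cE$ is $O(x)$-Lipschitz within $O(x)$ of $\ts$, and $\cE(\theta)\ge cx^2$. This proves \eqref{eq:refit}.

To transfer part 1, apply \eqref{eq:refit} at $\hat\lambda$ and at the minimizer of $\cE(\hat\theta(\lambda))$ over $\Lambda$. It applies at these points by Step 3 and by \eqref{eq:oracle}, respectively. To transfer part 2, note that either $|h_{[n]}(\hat\lambda)|>x_1$, so that $\cE(\hat\theta(\hat\lambda))\ge M/n$, or \eqref{eq:refit} applies at $\hat\lambda$ for every $k$. \qed

\section{Proofs for Results in Sections \ref{sec:ex} and \ref{sec:folds}}\label{app:folds}

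\begin{proof}[Proof of Corollary \ref{cor:folds}]
Block folds and contiguous folds satisfy $n/(2K)\le|V_k|\le2n/K$, so $|T_k|\ge n/4$. By Chernoff's bound, shuffled folds satisfy the same w.p.a.1, and we condition on the assignment. After enlarging $A$, \eqref{eq:short} gives Assumption \ref{as:var} with $\sigma=1$. Thus $\Var(u^T\xi_{T_k})$ is of order $1/n$ for $|u|=1$. Moreover,
\[
\Cov(u^T\xi_{V_k},u^T\xi_{T_k})=\frac1{|V_k||T_k|}\sum_{j\ge1}N_j\,u^TR_ju,
\]
where $N_j$ counts the pairs in $V_k\times T_k$ at distance $j$.

If $V_k$ consists of $J$ maximal intervals, then $N_j\le2jJ$ and $N_1\ge J$. For $b$-block folds, $J$ is of order $|V_k|/b$. So $\vartheta^+\le C/b$, and under the hypothesis of part 2, $\vartheta^-\ge c/b$. For contiguous folds, $J=1$ and $\vartheta^+\le CK/n$. For shuffled folds, Chernoff's bound applied to the disjoint pairs $(2i-1,2i)$ gives $N_1\ge cn/K$ for all $k$ w.p.a.1, so $\vartheta^-\ge c$ in part 2. In part 3, $\vartheta^+=0$. Since $\log(d/M)\ge A^{-1}\log d$, all claims follow from Theorem \ref{thm:cv}.
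\end{proof}

\begin{proof}[Verification of Example \ref{ex:qr}]
Assumption \ref{as:model} holds by the comments that follow it. The process $(X_i,\nu_i)$ is Markov, and the mutual information between its values at lag $j$ is $-\frac{d+1}2\log(1-a^{2j})$. By Pinsker's inequality we can take $q=O(\log n)$.

Here $\varepsilon_i=\frac12\operatorname{sign}(\nu_i)$ and $R_j=(2\pi)^{-1}a^j\arcsin(a^j)\,\mathrm{Id}$. The autocovariance matrix of one coordinate of the score is the entrywise product of the AR(1) correlation matrix and a covariance matrix with diagonal $1/4$. Its eigenvalues are therefore at least $(1-a)/(4(1+a))$. So \eqref{eq:short} and the hypothesis of Corollary \ref{cor:folds}(2) hold, with $A$ depending on $a$.

The best excess risk is $n^{-1/2+o(1)}$ by \eqref{eq:oracle} and the lower bound $x_0$ in Theorem \ref{thm:path}. The other claims follow from Corollary \ref{cor:folds} with $M=n^{0.9}$. Without the cap, use it with $M=n^{1-\epsilon}$ for an arbitrarily small fixed $\epsilon>0$.
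\end{proof}

\end{document}
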